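\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\D{{\cal D}}
\def\HH{{\cal H}}
\def\PP{{\cal P}}
\def\TT{{\cal T}}
\def\e{{\bf e}}

\begin{document}

\title{\large\bf On the integral smoothness of solutions to parabolic\\ and elliptic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The starting points of this text are the maximum principle of \cite{N} and the recent counterexample of \cite{LST}.
The exponents in \cite{N} do not depend on the ellipticity ratio. We show that no estimate of smoothness in the
Sobolev or Nikol'skii scale shares this property, and we find the power law by which the smoothness deteriorates.\bigskip

We deal with interior estimates for the parabolic equation
$$
\sigma(x,t)D_tu-\sum_{i,j=1}^n a_{ij}(x,t)D_iD_ju=0 \eqno(1.1)
$$
and for its elliptic counterpart, in which $u$ and $a_{ij}$ do not depend on $t$. The estimates may use only the bounds
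$$
1\le\sigma\le K;\qquad |\xi|^2\le\sum a_{ij}\xi_i\xi_j\le K|\xi|^2,\quad \xi\in\mathbb R^n. \eqno(1.2)
$$
The number of independent variables is denoted by $d$. Thus $d=n+1$ in the parabolic case and $d=n$ in the elliptic one.
For $d=2$ the gradient of a solution is locally bounded, see \cite[Ch.~12]{GT} and \cite{Kru}. So we always assume $d\ge3$.

The maximum estimates for such equations are due to A.D.~Aleksandrov \cite{Al} and N.V.~Krylov \cite{Kr}; see also
\cite{NU}, \cite{Ts}, \cite{N}. From them N.V.~Krylov and M.V.~Safonov \cite{KS} derived the H\"older estimate.
M.V.~Safonov \cite{Sa} and, in the parabolic case, L.~Silvestre \cite{Si} showed that its exponent tends to zero as
$K\to\infty$. Their solutions have a single singular point, so they do not exclude much better smoothness in the mean.
L.C.~Evans \cite{E} and F.-H.~Lin \cite{L} proved that small powers of the first and second derivatives are integrable.
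C.~Mooney \cite{M} showed that in the elliptic case the power $c(n)K^{1-n}$ is admissible, and A.~Sen \cite{Se} gave
a parabolic version of his method. The question whether $Du$ can be estimated in $L_1$ was posed in
\cite[Problem 1.3.1]{NTV}. N.Q.~Le, Q.~Sun and H.V.~Tran \cite{LST} answered it in the negative for elliptic equations
with $n=3$, $K=2^{81}$, and asked for the best integrability exponent of the gradient. Although this is not stated
there, by increasing a parameter in their construction one can bound the elliptic exponents defined below by $C/\log K$.

We consider three exponents:
\begin{itemize}
\item $s_1(K)$ is the best order of smoothness in $L_1$, i.e. the supremum of $s$ such that
$\int|u(x+h,t)-u(x,t)|\le C|h|^s\sup|u|$ in the interior;
\item $s_2(K)$ is the least Hausdorff codimension of the set of points at which a solution is not H\"older
continuous with exponent $\frac12$;
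\item $s_3(K)$ is the supremum of $s$ such that $\int|Du|^s\le C\sup|u|^s$ in the interior, for all strong solutions.
\end{itemize}
Here $C$ may depend on $d$, $K$ and $s$. We prove that, for parabolic and elliptic equations alike,
$$
s_1(K),\ s_2(K),\ s_3(K)=K^{1-d+o(1)}\qquad\mbox{as}\quad K\to\infty. \eqno(1.3)
$$
This answers the question of \cite{LST} up to the factor $K^{o(1)}$, which we do not remove. In particular, for any
$s,p>0$ there is a uniformly parabolic equation in two space variables with a solution that has no smoothness of order
$s$ in $L_p$. The main result is the upper bound in (1.3), and it is attained with diagonal matrices $(a_{ij})$.
The lower bound follows from Mooney's method.

Our solution is squeezed between two barriers. They force it to be negative on one network of thin tubes and positive
on another, at all scales. A single tube can carry a barrier if its relative width is about $K^{-\frac12}$; building
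blocks of this shape were suggested in \cite{M}. This alone would give the exponent $K^{\frac{1-d}2}$. The key point is
that a lattice of such tubes acts as a medium with ellipticity ratio about $K^{\frac12}$. It can therefore support a
coarser lattice of tubes of width $K^{-\frac14}$, and so on. The product of all these widths is nearly $K^{-1}$.
To pass from one lattice to the next we use one-dimensional correctors, akin to those of periodic homogenization and to
the laminates of \cite{LST}.

Section 2 contains the basic lemmata on barriers. The pivotal lemma, which puts a barrier on a thin network, is proved in
Section 3. Rough solutions are constructed in Section 4 (Theorem 4.1), and the matching estimates are given in
Section 5.\medskip

The following notation is used throughout. A point of $\mathbb R^d$ is $y=(y_1,\dots,y_d)$, where $y=(x,t)$ in the
parabolic case and $y=x$ in the elliptic one. In the latter case everything related to $t$ should be omitted.
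We put $\e=(\frac12,\dots,\frac12)\in\mathbb R^d$. ``Periodic'' means 1-periodic in every variable.

We write $\D_i=D_i^2$ if $y_i$ is a space variable and $\D_d=-D_t$ if $y_d=t$. Thus $\HH=\sum_i\D_i$ is the heat or the
Laplace operator. $Du$ is the spatial gradient. In the order $|\alpha|$ of a derivative $D^\alpha$ each
differentiation in $t$ is counted twice.

$F\circ y=(Fx,F^2t)$ is the dilation by $F>0$. We set $Q_r(y)=y+r\circ\,]-1,1[^d$ and $Q_r=Q_r(0)$. A {\it cell of size}
$r$ is a set $r\circ(k+[0,1]^d)$ with $k\in\mathbb Z^d$. Its volume is $r^{d_*}$, where $d_*=n+2$ in the parabolic
case and $d_*=n$ in the elliptic one. The Hausdorff dimension refers to the metric $|x-x'|+|t-t'|^{\frac12}$, and the
codimension is $d_*$ minus the dimension.

A {\it strong solution} is a function that belongs to $W^{2,1}_{p,loc}$ for all $p<\infty$ and satisfies (1.1) a.e.
with some measurable coefficients subject to (1.2). The class ${\cal S}_K$ is the closure in ${\cal C}(\overline{Q_1})$
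of the set of smooth solutions of equations (1.1), (1.2) with smooth coefficients.

The letters $C$, $c$, $C_\alpha$ stand for positive constants. In Sections 3 and 4 they may depend on $d$ and on a
fixed integer $m$, but not on the large parameter $b$, unless we write $C(b)$ or $c(b)$.

\section{Barriers. Basic lemmata}

We put
$$
\PP v=\min\Big\{\sum_i a_i\D_iv\ \Big|\ 1\le a_1,\dots,a_d\le K\Big\}.
$$
Let $V$ be the minimum of finitely many smooth functions. We call them the {\it branches} of $V$. A branch $v$ is
{\it active} at $y$ if $v(y)=V(y)$. We say that $V$ is a {\it barrier} at $y$ if $\PP v(y)\le0$ for every branch
active at $y$.\medskip

{\bf Lemma 2.1}. {\it Let $\cal O$ be a ball (in the parabolic case, the product of a ball and an interval). Let $V$ and
$V'$ be barriers at all points of $\overline{\cal O}$. Suppose that in $\overline{\cal O}$ we have $V+V'>0$, and
$|\HH v|\le\Lambda$ for all branches $v$ of $V$ and $V'$. Then there is a strong solution $u$ in $\cal O$ of an equation
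$$
\sum_i a_i(y)\D_iu=0,\qquad 1\le a_i\le K, \eqno(2.1)
$$
such that $-V'\le u\le V$ and $|\HH u|\le\Lambda$.}

\begin{proof}
We solve the double obstacle problem for $\HH$ by penalization, in the spirit of \cite{LS}. Let $u_k$ solve
$$
\HH u_k=k(u_k-V)_+-k(u_k+V')_-\quad\mbox{in}\quad{\cal O}
$$
with $u_k=V$ on the (parabolic) boundary. The right-hand side is Lipschitz and non-decreasing in $u_k$. Hence the solution
exists and is classical away from this boundary.

Suppose that $u_k-V$ attains a positive maximum at $y$, and let $v$ be a branch of $V$ active at $y$. Then $u_k-v$ also
attains its maximum at $y$, so $k(u_k-V)=\HH u_k\le\HH v\le\Lambda$ at this point. Thus $k(u_k-V)_+\le\Lambda$
everywhere. In the same way $k(u_k+V')_-\le\Lambda$. Therefore $|\HH u_k|\le\Lambda$, and a subsequence converges, locally
uniformly and weakly in $W^{2,1}_{p,loc}$, to a function $u$ with $-V'\le u\le V$ and $|\HH u|\le\Lambda$.

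On the open set $\{u<V\}$ we have $\PP u\le\HH u\le0$ a.e. The set $\{u=V\}$ is the finite union of the sets
$\{u=v=V\}$. Almost everywhere on such a set $\D_iu=\D_iv$ for all $i$, whence $\PP u\le0$. Similarly, $\PP(-u)\le0$ a.e.
in $\cal O$. So zero lies between the minimum and the maximum of $\sum a_i\D_iu$ over $a\in[1,K]^d$. A suitable convex
combination of the minimizing and maximizing vectors gives measurable coefficients in (2.1).
\end{proof}

{\bf Remark 2.1}. A strong solution $u$ in a neighbourhood of $\overline{Q_1}$ belongs to ${\cal S}_K$. Indeed, mollify
the coefficients and solve the resulting equation in a domain slightly larger than $Q_1$ with boundary data $u$. The
mollified operator applied to $u$ tends to zero in $L_d$. So the smooth solutions converge to $u$ uniformly, by the
Aleksandrov--Krylov estimate (\cite{Al}; \cite[Theorem 4.1 and Remark 4.2]{N}).\medskip

For $w>0$ we denote by $I_w$ the closed $w$-neighbourhood of $\mathbb Z$ in $\mathbb R$. We define the set of {\it nodes}
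and the set of {\it tubes} by
$$
\Gamma_w=I_w^d;\qquad T_w=\{z\in\mathbb R^d\ \big|\ z_i\in I_w\ \mbox{for at least $d-1$ indices $i$}\}.
$$
Since $2(d-1)>d$, we have
$$
T_w\cap(T_w+\e)=\emptyset\qquad\mbox{for}\quad w<\tfrac14. \eqno(2.2)
$$
This is where the assumption $d\ge3$ enters.

Let $0<w\le\frac1{10}$ and $0<\delta\le\frac13$. We put $\mu=w^{-1}\log\frac1\delta$ and choose two smooth periodic
functions of one variable. The function $\chi=\chi_w\ge0$ is supported in $I_w$, has mean value one and satisfies
$|\chi^{(k)}|\le C_kw^{-k-1}$. The function $\psi$ takes values in $[0,1]$, vanishes on $I_w$, equals one outside
$I_{2w}$ and satisfies $|\psi^{(k)}|\le C_kw^{-k}$.

Let $\phi_i=\phi_i(z_i)$ be the periodic solution of
$$
\D_i\phi_i=\chi-1,\qquad\phi_i(0)=0.
$$
Then $|\phi_i|\le1$, and also $|\phi_i'|\le1$ if $z_i$ is a space variable. Finally, we set
$$
f=\delta^{-2\psi};\qquad \Psi_i(z)=(2+\phi_i(z_i))\prod_{j\ne i}f(z_j),\quad i=1,\dots,d.
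$$

{\bf Lemma 2.2}. {\it The following holds.

{\rm1.} $|D^\alpha\Psi_i|\le C_\alpha\mu^{|\alpha|}\Psi_i$.

{\rm2.} $\min_i\Psi_i\le3$ on $T_w$, and $\min_i\Psi_i\ge\delta^{-2}$ outside $T_{2w}$.

{\rm3.} If $z_i\notin I_w$, then $\D_i\Psi_i(z)\le-\frac13\Psi_i(z)$.

{\rm4.} If $z_i\in I_w$ and $\Psi_i(z)\le4\min_l\Psi_l(z)$, then $\Psi_i(z)\le12^d$.}

\begin{proof}
The first three statements follow from the definitions, since $1\le2+\phi_i\le3$, $f\ge1$ and $|f^{(k)}|\le C_k\mu^kf$.
In the last one $f(z_i)=1$, so for every $l$
$$
\prod_jf(z_j)\le\Psi_i(z)\le4\Psi_l(z)\le\frac{12}{f(z_l)}\prod_jf(z_j).
$$
Hence $f(z_l)\le12$ for all $l$, and the statement follows.
\end{proof}

Let $v$ and $M>0$ be smooth functions in $\mathbb R^d$, and let $A,\nu\ge1$. We say that the {\it pair} $(v,M)$ is
{\it of type} $(A,\nu)$ if for all $\alpha$ and $j$
$$
|D^\alpha M|\le C_\alpha\nu^{|\alpha|}M;\qquad |D^\alpha\D_jv|\le C_\alpha A\nu^{|\alpha|}M. \eqno(2.3)
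$$
When a new pair is produced from an old one, its constants $C_\alpha$ will depend only on $d$ and on the old constants.
A sum of pairs of the same type is again of this type. We say that the pair is {\it good} at $y$ if
$$
\min_j\D_jv(y)\le-M(y).
$$
In this case $\PP v(y)\le0$ provided $K\ge dC_0A$.

Given $F\ge1$, we write $z=F\circ y$ and define a {\it linear} map of pairs
$$
\TT(v,M)=\Big(v^*,\frac M4\Big),\qquad v^*=v+F^{-2}\sum_j(\D_jv+M)\,\phi_j(z_j).
$$
We also introduce the pairs
$$
P_i=\Big(\delta\Psi_i(z),\ \frac14\delta F^2\Psi_i(z)\Big).
$$
By Lemma 2.2 they are of type $(\mu^2,F\mu)$ as functions of $y$.\medskip

{\bf Lemma 2.3}. {\it Let $(v,M)$ be of type $(A,\nu)$. There is $c>0$, depending only on $d$ and on the constants in
{\rm(2.3)}, with the following properties.

{\rm1.} If $A\nu\le cF$, then $\TT(v,M)$ is of type $(A/w,F\mu)$, and $|v^*-v|\le CAF^{-2}M$.

{\rm2.} Let in addition $\delta F^2\mu^2\le c\inf M$, and let $\Psi_i(z)\le4\min_l\Psi_l(z)$ at $z=F\circ y$. If
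$z\notin\Gamma_w$ or if $(v,M)$ is good at $y$, then $\TT(v,M)+P_i$ is good at $y$.}

\begin{proof}
Put $g_j=\D_jv+M$. Direct differentiation gives
$$
\D_jv^*=g_j\chi(z_j)-M+r_j;\qquad r_j=2F^{-1}\phi_j'(z_j)D_jg_j+F^{-2}\sum_l\phi_l(z_l)\D_jg_l. \eqno(2.4)
$$
The first term of $r_j$ is absent if $y_j=t$. Since $\nu\le F$, (2.3) implies
$$
|D^\alpha r_j|\le C_\alpha\frac{A\nu}F\Big(\frac Fw\Big)^{|\alpha|}M;\qquad
|D^\alpha(g_j\chi(z_j))|\le C_\alpha\frac Aw\Big(\frac Fw\Big)^{|\alpha|}M.
$$
As $w^{-1}\le\mu$ and $|\phi_j|\le1$, the first statement follows.

For small $c$ we have $|r_j|\le M/2$. So (2.4) shows that
$$
\D_jv^*(y)\le-\tfrac12M(y)\qquad\mbox{if}\quad z_j\notin I_w\quad\mbox{or}\quad g_j(y)\le0. \eqno(2.5)
$$
Let $(\widetilde v,\widetilde M)=\TT(v,M)+P_i$. If $z_i\notin I_w$, then by (2.5) and part 3 of Lemma 2.2
$$
\D_i\widetilde v\le-\tfrac12M-\tfrac13\delta F^2\Psi_i\le-\widetilde M.
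$$
If $z_i\in I_w$, then $\Psi_i(z)\le12^d$ by part 4 of Lemma 2.2. By assumption, (2.5) applies to some index $j$. For this
index
$$
\D_j\widetilde v+\widetilde M\le-\tfrac14M+C\delta F^2\mu^2\le0,
$$
provided $c$ is small.
\end{proof}

\section{Barriers on thin networks}

We fix an integer $m\ge1$. Let $b$ be a large odd integer, and let $K\ge b^{2^m+1}$. We put
$$
\aligned
&w_0=w_{m+1}=\tfrac1{10};\qquad w_k=b^{-2^{k-1}}\quad(1\le k\le m);\\
&B=b^{2^{m+2}};\qquad N=B^{8(d+3)(2m+1)};\qquad N_k=B^k\quad(0\le k\le m);\qquad N_{m+1}=N.
\endaligned
$$

{\bf Pivotal Lemma}. {\it Let $(H,M)$ be a pair of type $(1,N^{\frac12})$ with constants $C_\alpha$ independent of $b$,
and let $N^{-\frac23}\le M\le1$. If $b$ is large enough, depending only on $d$, $m$ and these constants, then there is a
minimum $R$ of finitely many smooth functions with the following properties. We write $z^k=(NN_k)\circ y$,
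$k=0,\dots,m+1$.

{\rm(a)} $R\ge H-N^{-1}$ everywhere.

{\rm(b)} $R(y)\ge H(y)+10$ if $z^k\notin T_{2w_k}$ for some $k$.

{\rm(c)} $R(y)\le H(y)+2N^{-1}$ if $z^k\in T_{w_k}$ for all $k$.

{\rm(d)} $R$ is a barrier at $y$ if $z^0\notin\Gamma_{w_0}$ or if $(H,M)$ is good at $y$.

{\rm(e)} $|\HH v|\le C(b)$ for all branches $v$ of $R$.}

\begin{proof}
{\bf Step 1}. Put $\delta=N^{-5}$ and $F_k=NN_k$. Denote by $\mu_k$, $\Psi_{k,i}$, $\TT_k$, $P_{k,i}$ the objects of
Section 2 corresponding to $w=w_k$, $F=F_k$. For every sequence $\iota=(i_0,\dots,i_{m+1})$ of indices from
$\{1,\dots,d\}$ we define the pairs
$$
\Pi_{-1}=(H,M);\qquad\Pi_k=\TT_k\Pi_{k-1}+P_{k,i_k},\quad k=0,\dots,m+1.
$$
Let $v_\iota$ be the first component of $\Pi_{m+1}$, and let $R=\min_\iota v_\iota$.

We check that Lemma 2.3 applies at each step. Set $L=\log\frac1\delta\le C\log b$ and
$$
A_k=L^2b^{2^k}\quad(0\le k\le m);\qquad A_{m+1}=A_m.
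$$
The widths were chosen so that
$$
\mu_k^2\le100A_k;\qquad A_{k-1}/w_k\le10A_k\quad(k\ge1);\qquad A_k\mu_k=o(B)\quad\mbox{as}\quad b\to\infty. \eqno(3.1)
$$
We claim that $\Pi_k$ is of type $(A_k,F_k\mu_k)$. At the step $k=0$ the ratio $A\nu/F$ of Lemma 2.3 equals
$N^{-\frac12}$. At a step $k\ge1$ it equals $A_{k-1}\mu_{k-1}F_{k-1}/F_k=o(1)$, since $F_k\ge BF_{k-1}$. So the claim
follows by induction from part 1 of Lemma 2.3 and (3.1).

The second component of $\Pi_{k-1}$ is at least $4^{-m-1}N^{-\frac23}$, while $\delta F_k^2\mu_k^2\le BN^{-1}$. Hence the
additional assumption in part 2 of Lemma 2.3 also holds for large $b$.

The second component of $\Pi_{m+1}$ does not exceed $C(b)$. Together with (2.3) this gives (e).\medskip

{\bf Step 2}. Since the maps $\TT_k$ are linear,
$$
v_\iota=\widetilde H+\sum_{k=0}^{m+1}\widetilde\Psi_{k,i_k};\qquad
R=\widetilde H+\sum_{k=0}^{m+1}\min_i\widetilde\Psi_{k,i}. \eqno(3.2)
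$$
Here $\widetilde H$ and $\widetilde\Psi_{k,i}$ are the first components of $\TT_{m+1}\cdots\TT_0(H,M)$ and
$\TT_{m+1}\cdots\TT_{k+1}P_{k,i}$, respectively. As in Step 1, part 1 of Lemma 2.3 applies to each of these summands
separately. It shows that every map $\TT_l$ changes the summand originating from $H$ by at most $CA_mN^{-2}$. For $l>k$
it changes the summand originating from $P_{k,i}$ by at most
$$
CA_mF_l^{-2}\cdot\delta F_k^2\Psi_{k,i}(z^k)\le CA_mB^{-2}\cdot\delta\Psi_{k,i}(z^k).
$$
Therefore, for large $b$,
$$
|\widetilde H-H|\le N^{-1};\qquad
\tfrac12\delta\Psi_{k,i}(z^k)\le\widetilde\Psi_{k,i}(y)\le2\delta\Psi_{k,i}(z^k). \eqno(3.3)
$$
Now (a), (b) and (c) follow from (3.2), (3.3) and part 2 of Lemma 2.2.\medskip

{\bf Step 3}. Let $y$ be as in (d), and let $v_\iota$ be active at $y$. By (3.2), for every $k$ the index $i_k$ minimizes
$\widetilde\Psi_{k,i}(y)$. Hence (3.3) gives $\Psi_{k,i_k}(z^k)\le4\min_l\Psi_{k,l}(z^k)$. Part 2 of Lemma 2.3 shows
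successively that $\Pi_0,\Pi_1,\dots,\Pi_{m+1}$ are good at $y$. Since $K\ge b^{2^m+1}\ge CA_{m+1}$ for large $b$, we
obtain $\PP v_\iota(y)\le0$.
\end{proof}

\section{Rough solutions}

{\bf Theorem 4.1}. {\it Let $d\ge3$ and $0<\varkappa<1$. Let $K\ge K_0(d,\varkappa)$, and put $s=K^{1-d+\varkappa}$.
There is a sequence of strong solutions $u_J$ of equations {\rm(2.1)} which converges uniformly in $\overline{Q_1}$ to
a function $u\in{\cal S}_K$, such that the following holds.

{\rm(i)} For every $0<p\le K$, with shifts $h$ in the space variables only,
$$
\limsup_{h\to0}\ |h|^{-s}\int\limits_{Q_{1/2}}|u(y+h)-u(y)|^p\,dy=\infty.
$$

{\rm(ii)} The function $u$ vanishes on a compact set $E\subset Q_{1/2}$ of Hausdorff dimension at least $d_*-s$. For
every $y\in E$ and for both signs,
$$
r^{-s}\sup_{Q_r(y)}(\pm u)\to\infty\qquad\mbox{as}\quad r\to0.
$$

{\rm(iii)} $\int_{Q_{1/2}}|Du_J|^s\,dy\to\infty$ as $J\to\infty$.}

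\begin{proof}
We fix $m$ such that
$$
(d-1)\,\frac{2^m-1}{2^m+1}>d-1-\varkappa. \eqno(4.1)
$$
Let $b$ be the largest odd integer with $b^{2^m+1}\le K$. Then $b$ is large and $K\le B$. We use the notation of
Section 3.\medskip

{\bf 1}. We begin with a cut-off function for the network. For $a=2,3,4$ put
$$
W_a=\{z\ \big|\ N_k\circ z\in T_{aw_k}\ \mbox{for}\ k=1,\dots,m\}.
$$
The $k$-th condition defines a union of cells of size $N_{k+1}^{-1}$. It occupies the same fraction, at most
$d(2aw_k)^{d-1}$, of every cell of size $N_k^{-1}$. Hence $W_a$ is a periodic union of cells of size $N^{-1}$, and its
density does not exceed $C\prod_{k=1}^m w_k^{d-1}$.

Let $G$ be the union of those cells of size $N^{-1}$ that meet neither $W_4$ nor $W_4+\e$. A translate of a cell meets at
most $3^d$ cells. So the density of $G$ is at least $1-\theta$, where
$$
\theta=C_1b^{-(d-1)(2^m-1)},\qquad C_1=C_1(d,m)\ge1.
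$$
We put $\lambda=1-N^{-\frac14}$. Note that $KN^{-\frac14}\le B^{-d}\le\theta$. Using also (4.1), for large $K$ we have
$$
\lambda^K\ge1-\theta\ge N^{-\theta};\qquad 2\theta<s. \eqno(4.2)
$$

Let $0\le\beta_k\le1$ be a smooth periodic function equal to one on $T_{2w_k}$ and to zero outside $T_{3w_k}$, with
$|D^\alpha\beta_k|\le C_\alpha w_k^{-|\alpha|}$. We set
$$
\beta(z)=\prod_{k=1}^m\beta_k(N_k\circ z)+\prod_{k=1}^m\beta_k(N_k\circ(z+\e)).
$$
Then $\beta\ge0$, $\beta(z+\e)=\beta(z)$, and $|D^\alpha\beta|\le C_\alpha N^{|\alpha|/8}$. The support of $\beta$ lies in
$W_3\cup(W_3+\e)$, and $2N_m/N\le w_m$. Therefore,
$$
\beta\ge1\quad\mbox{on}\quad W_2;\qquad\beta=0\quad\mbox{in}\quad Q_{2/N}(z)\quad\mbox{for}\quad z\in G. \eqno(4.3)
$$

{\bf 2}. Next we define the pairs to which the Pivotal Lemma will be applied. Let $\gamma=B^{-2m-1}$, so that
$\gamma^{-d-3}=N^{\frac18}$. We have
$$
z\in\Gamma_\gamma\quad\Longrightarrow\quad N_k\circ z\in\Gamma_{w_k}\quad\mbox{for}\quad k=0,\dots,m. \eqno(4.4)
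$$
Let $\omega$ be the periodic solution with zero mean of the equation
$$
\HH\omega=\prod_i\chi_\gamma(z_i)-1.
$$
Expansion in the Fourier series gives $|D^\alpha\omega|\le C_\alpha\gamma^{-d-|\alpha|}$. For $j=0,1,\dots$ we put
$$
H_j(z)=-1+N^{-\frac12}\omega(z)+\sum_{l=1}^{j-1}4^l\beta(N^{-l}\circ z);\qquad
M=\frac{N^{-\frac12}}{2d^2}\Big(1+\sum_i(\D_i\omega)^2\Big)^{\frac12}.
$$

We have $|\omega|+|\D_i\omega|\le CN^{\frac18}$, and $|D^\alpha\D_i\omega|\le C_\alpha N^{|\alpha|/8}$ for $|\alpha|\ge1$.
Any derivative $D^\alpha\D_i$ of the sum over $l$ is bounded by $C_\alpha N^{-\frac74}$, uniformly in $j$. Consequently
$N^{-\frac23}\le M\le1$, and $(H_j,M)$ is of type $(1,N^{\frac12})$ with constants independent of $b$ and $j$.

Outside $\Gamma_\gamma$ we have $\sum_i\D_i\omega=-1$. There the number $q=-\min_i\D_i\omega$ satisfies $1\le dq$ and
$|\D_i\omega|\le dq$, whence $N^{-\frac12}q\ge2M$. The sum over $l$ contributes less than $M$ to $\D_iH_j$. So $(H_j,M)$ is
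good outside $\Gamma_\gamma$.\medskip

{\bf 3}. Let $R_j$ be the function given by the Pivotal Lemma for $(H_j,M)$. We set
$$
V_j(y)=\lambda^jR_j(N^j\circ y);\qquad S_j(y)=\lambda^j\sum_{l=1}^{j-1}4^{j-l}\beta(N^l\circ y).
$$
Clearly $0\le S_j\le S_{j+1}$. Since $N$ is odd, $N^l\circ\e-\e\in\mathbb Z^d$, and therefore $S_j(y\pm\e)=S_j(y)$.
Put $\eta=N^{-\frac13}$, so that $N^{-\frac12}|\omega|+2N^{-1}\le\eta$. Properties (a), (b), (c) give
$$
V_j(y)\ge S_j(y)-(1+\eta)\lambda^j\quad\mbox{for all}\ y; \eqno(4.5)
$$
$$
V_j(y)\ge8\lambda^j\quad\mbox{if}\ (N^{j+1}N_k)\circ y\notin T_{2w_k}\ \mbox{for some}\ k; \eqno(4.6)
$$
$$
V_j(y)\le S_j(y)-(1-\eta)\lambda^j\quad\mbox{if}\ (N^{j+1}N_k)\circ y\in T_{w_k}\ \mbox{for all}\ k. \eqno(4.7)
$$
Here $k$ runs over $0,\dots,m+1$.\medskip

{\bf 3a}. We claim that $V^J=\min_{0\le j\le J}V_j$ is a barrier at every point $y\notin\Gamma_\gamma$. By (d), $V_j$ is a
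barrier at $y$ unless
$$
N^j\circ y\in\Gamma_\gamma\qquad\mbox{and}\qquad N^{j+1}\circ y\in\Gamma_{1/10}.
$$
Suppose that both inclusions hold. Then $j\ge1$. By (4.4), $(N^jN_k)\circ y\in\Gamma_{w_k}$ for $k\le m$, and the second
inclusion gives the same for $k=m+1$. Thus (4.7) applies to $V_{j-1}$. Since $1-\eta>(1+\eta)\lambda$, we get
$$
V_{j-1}(y)\le S_{j-1}(y)-(1-\eta)\lambda^{j-1}<S_j(y)-(1+\eta)\lambda^j\le V_j(y).
$$
So in this case no branch of $V_j$ is active for $V^J$ at $y$, and the claim follows.\medskip

{\bf 3b}. We claim that $V^J(y)+V^J(y+\e)>0$ everywhere. It is enough to prove that $V_j(y)+V_l(y')>0$ for $j\le l$ and
$y'=y\pm\e$. If $V_j(y)\ge8\lambda^j$, this follows from (4.5). Otherwise (4.6) shows that
$$
(N^{j+1}N_k)\circ y\in T_{2w_k}\qquad\mbox{for all}\quad k=0,\dots,m+1. \eqno(4.8)
$$

Let $l=j$ or $l=j+1$. Taking $k=0$ or $k=m+1$, respectively, we see that $N^{l+1}\circ y\in T_{1/5}$. By (2.2),
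$N^{l+1}\circ y'\notin T_{1/5}$. Hence $V_l(y')\ge8\lambda^l>2\lambda^j\ge-V_j(y)$.

Let $l\ge j+2$. By (4.8), $N^{j+1}\circ y\in W_2$. So (4.3) gives $S_l(y')=S_l(y)\ge4\lambda^{j+2}\ge3\lambda^j$.
By (4.5), $V_j(y)+V_l(y')\ge3\lambda^j-2(1+\eta)\lambda^j>0$.\medskip

{\bf 4}. Let $y^0=(x^0,t^0)=\frac12\e$ and ${\cal O}=\{|x-x^0|<\frac18,\ |t-t^0|<\frac18\}$. Neither $\overline{\cal O}$ nor
$\overline{\cal O}+\e$ meets $\Gamma_\gamma$. We apply Lemma 2.1 to $V=V^J$ and $V'=V^J(\cdot+\e)$. Taking (e) into
account, we obtain strong solutions $u_J$ in $\cal O$ such that
$$
-V_j(y+\e)\le u_J(y)\le V_j(y)\quad\mbox{for}\quad j\le J;\qquad|\HH u_J|\le C(b)N^{2J}. \eqno(4.9)
$$
The case $j=0$ shows that $|u_J|\le C(b)$. By the H\"older estimate of \cite{KS}, a subsequence converges locally
uniformly to a function $u$, and $u$ satisfies the first inequalities in (4.9) for all $j$.

Let $\rho=\frac1{10d}$, so that $\overline{Q_\rho(y^0)}\subset{\cal O}$. The change of variables $y\mapsto y^0+\rho\circ y$
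preserves the form (2.1). After this change $u\in{\cal S}_K$ by Remark 2.1. It remains to verify (i)--(iii) with
$Q'=Q_{\rho/2}(y^0)$ in place of $Q_{1/2}$.\medskip

{\bf 5}. Let $E_0\subset Q_{\rho/4}(y^0)$ be a cell of size $N^{-1}$. For $j\ge1$ let $E_j$ be the union of those cells of
size $N^{-j-1}$ in $E_{j-1}$ on which $N^j\circ y\in G$. All cells of $E_{j-1}$ contain the same number of cells of $E_j$.
By (4.2), this number is at least $N^{d_*-\theta}$. Hence $|E_j|\ge c(b)N^{-j\theta}$. By the mass distribution principle,
applied to the measure giving equal masses to the cells of each $E_j$, the set $E=\bigcap E_j$ has dimension at least
$d_*-\theta$. Moreover, (4.3) shows that
$$
S_j=0\quad\mbox{in}\quad Q_{2N^{-j-1}}(y)\quad\mbox{for}\quad y\in E_j. \eqno(4.10)
$$

Let $Y_j$ be the set of $y\in E_j$ such that the first $d-1$ coordinates of $N^{j+1}\circ y$ lie in $I_{1/(10N)}$. These
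are space coordinates. The set $Y_j$ occupies a fraction $c(b)$ of every cell of $E_j$. Put
$$
h_j=\tfrac12N^{-j-1}(1,\dots,1,0).
$$
If $y\in Y_j$, then the condition in (4.7) holds at $y$, since $N_k/(10N)\le w_k$. It also holds at $y+h_j+\e$, since the
first $d-1$ coordinates of $N^{j+1}\circ(h_j+\e)$ are integers. By (4.10), $S_j$ vanishes at both points. Now (4.7) and
(4.9) yield
$$
u(y)\le-\tfrac12\lambda^j,\qquad u(y+h_j)\ge\tfrac12\lambda^j\qquad\mbox{for}\quad y\in Y_j. \eqno(4.11)
$$
The same inequalities hold for $u_J$ if $J\ge j$.\medskip

{\bf 6}. For $p\le K$, (4.11) and (4.2) give
$$
\int\limits_{Y_j}|u(y+h_j)-u(y)|^p\,dy\ge\lambda^{jK}|Y_j|\ge c(b)N^{-2j\theta}\ge c(b)|h_j|^{2\theta}. \eqno(4.12)
$$
Since $2\theta<s$, this proves (i).

If $y\in E$, then $Q_{2N^{-j-1}}(y)$ contains a point of $Y_j$ together with its shift by $h_j$. So $u(y)=0$ by
continuity, and $\sup_{Q_r(y)}(\pm u)\ge c(b)r^\theta$ for small $r$. This proves (ii).

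Finally, (4.12) for the function $u_J$ with $j=J$ and $p=1$ implies
$$
\int\limits_{Q'}|Du_J|\,dy\ge c(b)N^{J(1-2\theta)}.
$$
On the other hand, (4.9) and the interior gradient estimate for $\HH$ in $Q_{N^{-J}}(y)$ give $|Du_J|\le C(b)N^J$ in $Q'$.
As $s<1$, we conclude that $\int_{Q'}|Du_J|^s\,dy\ge c(b)N^{J(s-2\theta)}\to\infty$.
\end{proof}

{\bf Remark 4.1}. The limit $u$ is itself a strong solution of an equation (2.1) outside a closed null set. Indeed, let
$U\subset{\cal O}$ be the open set where $\beta(N^l\circ y)>0$ for some $l\ge1$. It has full measure, since $\beta>0$ on a
cell of size $N^{-1}$. By (4.5), $V_j(y)$ and $V_j(y+\e)$ tend to $+\infty$ locally uniformly in $U$. So, locally in $U$,
the two barriers do not depend on $J$ for large $J$. Since $\HH u_J=0$ off the contact sets, the functions $\HH u_J$ are
locally bounded in $U$ uniformly in $J$. Hence the last paragraph of the proof of Lemma 2.1 applies to $u$ in $U$.\medskip

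{\bf Remark 4.2}. Dividing (1.1) by $\sigma$ and stretching the time variable, we obtain examples with $\sigma\equiv1$ and
ellipticity ratio $K^2$. The sharpness claimed in (1.3) refers to the normalization (1.2).

\section{Sharpness of Theorem 4.1}

For elliptic equations the next lemma is the interior $W^{2,\varepsilon}$ estimate of \cite{M}. For parabolic equations
compare \cite{Se}. We give a proof because we need the exponent under the normalization (1.2). It is Mooney's argument,
combined with the convex-monotone hull of \cite{NU} and the map used in \cite{Ts}. In this Section the constants depend
only on $d$.

For a smooth function $u$ and $\Lambda\ge1$ we denote by $X_\Lambda$ the set of $(x,t)\in Q_1$ such that
$$
u(x',t')\ge u(x,t)+Du(x,t)\cdot(x'-x)-\Lambda(|x'-x|^2+t-t') \eqno(5.1)
$$
for all $(x',t')\in\overline{Q_1}$ with $t'\le t$. These sets are closed in $Q_1$ and increase with $\Lambda$.\medskip

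{\bf Lemma 5.1}. {\it Let $u$ be a smooth solution of {\rm(1.1), (1.2)} in $\overline{Q_1}$, and let $|u|\le1$. Then}
$$
|Q_{3/4}\setminus X_\Lambda|\le C\Lambda^{-\varepsilon},\qquad\mbox{\it where}\quad\varepsilon=c(d)K^{1-d}\le\tfrac12.
$$

\begin{proof}
In the elliptic case we regard $u$ as a function of $(x,t)$ independent of $t$. We put $u_\Lambda=u+\Lambda(|x|^2-t)$. Let
$\widehat u_\Lambda(x,t)$ be the supremum of $\ell(x)$ over all affine functions $\ell$ of $x$ that do not exceed
$u_\Lambda$ in $\overline{Q_1}$ up to time $t$. This function is continuous in $Q_1$, convex in $x$ and non-increasing in
$t$, and $X_\Lambda=\{\widehat u_\Lambda=u_\Lambda\}$. The function $g=\widehat u_\Lambda+\Lambda(|x|^2-t)$ satisfies
$$
2\Lambda(|x|^2-t)-1\le g\le u_{2\Lambda}\le2\Lambda(|x|^2-t)+1. \eqno(5.2)
$$

{\bf 1}. Let $r'=r+3\Lambda^{-\frac12}\le1$ and $(x^0,t^0)\in Q_r\setminus X_\Lambda$. Let $\ell(x)=\xi\cdot x+\zeta$ be a
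supporting function of $g(\cdot,t^0)$ at $x^0$. Then
$$
g(x,t)\ge\ell(x)+\Lambda(|x-x^0|^2+t^0-t)\qquad\mbox{for}\quad t\le t^0. \eqno(5.3)
$$
Since $g<u_{2\Lambda}$ at $(x^0,t^0)$, we have $u_{2\Lambda}>\ell$ for $t\le t^0$. By (5.2),
$u_{2\Lambda}(x^0,t^0+\Lambda^{-1})\le\ell(x^0)$. So $u_{2\Lambda}$ first touches $\ell$ at a point $(x^1,t^1)$ with
$t^0<t^1\le t^0+\Lambda^{-1}$. By (5.2), $\ell(x^1)\ge g(x^1,t^0)-4$, and then (5.3) gives
$|x^1-x^0|\le2\Lambda^{-\frac12}$. Thus $(x^1,t^1)\in X_{2\Lambda}\cap Q_{r'}$.

This point does not belong to $X_\Lambda$. Otherwise the convex function $g(\cdot,t^1)$ would touch
$u_{2\Lambda}(\cdot,t^1)$ from below at $x^1$, and hence $g(\cdot,t^1)\ge\ell$. But $g(x^0,t^1)<g(x^0,t^0)=\ell(x^0)$.

Therefore $(\xi,\zeta)$ belongs to the image of the set $X=(X_{2\Lambda}\setminus X_\Lambda)\cap Q_{r'}$ under the map
$$
\Phi=(Du_{2\Lambda},\ u_{2\Lambda}-x\cdot Du_{2\Lambda}).
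$$

{\bf 2}. For fixed $t^0$ the correspondence $x^0\mapsto\xi$ expands distances at least by the factor $2\Lambda$. For fixed
$\xi$ the number $\zeta=\inf_x(g(x,t^0)-\xi\cdot x)$ decreases in $t^0$ at a rate at least $\Lambda$. By the Fubini theorem,
$|\Phi(X)|\ge\Lambda^{n+1}|Q_r\setminus X_\Lambda|$.

The Jacobian of $\Phi$ equals $|D_tu_{2\Lambda}\cdot\det D^2u_{2\Lambda}|$. Consider the eigenvalues of $D^2u$ and, in the
parabolic case, also the number $-D_tu$. On $X_{2\Lambda}$ these $d$ numbers are at least $-4\Lambda$. By the equation,
some linear combination of them with coefficients in $[1,K]$ vanishes. So one of them is non-positive, and all of them are
at most $4dK\Lambda$. Hence the Jacobian does not exceed $CK^{d-1}\Lambda^{n+1}$ on $X$, and we arrive at
$$
|Q_r\setminus X_\Lambda|\le CK^{d-1}\,|(X_{2\Lambda}\setminus X_\Lambda)\cap Q_{r'}|. \eqno(5.4)
$$

{\bf 3}. Let $r_k=\frac34+3\sum_{i\ge k}2^{-\frac i2}$ and $m_k=|Q_{r_k}\setminus X_{2^k}|$. For all $k$ such that $r_k\le1$,
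(5.4) gives $m_{k+1}\le CK^{d-1}(m_k-m_{k+1})$. Thus $m_{k+1}\le(1-cK^{1-d})m_k$, which proves the Lemma.
\end{proof}

{\bf Theorem 5.1}. {\it Let $u\in{\cal S}_K$, $|u|\le1$, and let $\varepsilon=c(d)K^{1-d}$ be as in Lemma 5.1.

{\rm(i)} For spatial shifts with $|h|\le\frac14$ we have $\int_{Q_{1/2}}|u(y+h)-u(y)|\,dy\le C|h|^\varepsilon$.

{\rm(ii)} For all $y\in Q_{1/2}$ outside a set of Hausdorff dimension at most $d_*-\varepsilon$, the oscillation of $u$
in $Q_r(y)$ is $O(r^{\frac12})$ as $r\to0$.

{\rm(iii)} If $u$ is a strong solution, then $\int_{Q_{1/2}}|Du|^\varepsilon\,dy\le C$.}

\begin{proof}
Let $u$ be smooth. We apply Lemma 5.1 to $u$ and $-u$ and note that (5.1) implies $|Du|\le C\Lambda^{\frac12}$ on
$X_\Lambda\cap Q_{3/4}$. We obtain a set $Z_\Lambda$ with $|Z_\Lambda|\le C\Lambda^{-\varepsilon}$ and the following property.
For every $(x,t)\in Q_{3/4}\setminus Z_\Lambda$ there is a vector $\xi$, $|\xi|\le C\Lambda^{\frac12}$, such that
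$$
|u(x',t')-u(x,t)-\xi\cdot(x'-x)|\le\Lambda(|x'-x|^2+t-t')\qquad\mbox{for}\quad t'\le t. \eqno(5.5)
$$
This statement passes to uniform limits if we take the lower limit of the exceptional sets. So it holds for all
$u\in{\cal S}_K$.

Statement (i) follows from (5.5) with $\Lambda=|h|^{-1}$. For a strong solution $\xi=Du(x,t)$. Hence the set where
$|Du|^\varepsilon>\tau$ has measure at most $C\tau^{-2}$ in $Q_{1/2}$, and (iii) follows.

For (ii) we use a covering argument as in \cite{ASS}. Let $r=2^{-k}$ be small. We call a cell of size $r$ meeting $Q_{1/2}$
bad if the oscillation of $u$ over the union of this cell and its neighbours exceeds $C_2r^{\frac12}$. Let $C_2(d)$ be large.
By (5.5), a bad cell shifted by $2r^2$ forward in time lies in $Z_{1/r}$ (no shift is needed in the elliptic case). So there
are at most $Cr^{\varepsilon-d_*}$ bad cells of size $r$. The set of points that lie in bad cells for infinitely many $k$
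therefore has dimension at most $d_*-\varepsilon$. At all other points the oscillation is $O(r^{\frac12})$.
\end{proof}

{\bf Remark 5.1}. Theorems 4.1 and 5.1 show that $c(d)K^{1-d}\le s_i(K)\le K^{1-d+\varkappa}$ for $i=1,2,3$ and
$K\ge K_0(d,\varkappa)$. This is (1.3).

\end{document}
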